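\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\T}{\mathcal T}
\newcommand{\CC}{\mathcal C}
\newcommand{\HH}{\mathbb H^3}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\core}{\operatorname{core}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\title[Inflexibility with Cusps]{Geometric Inflexibility with Cusps and a Quantitative Ending Lamination Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove an inflexibility theorem for hyperbolic 3-manifolds with rank-one cusps, in which the decay is exponential in the distance measured outside the cusps. We deduce a quantitative ending lamination theorem for all surfaces of finite type: singly and doubly degenerate surface groups are locally H\"older functions of their ending laminations. No bounded geometry is assumed. As an application, for a pseudo-Anosov map $\psi$ of any punctured surface, the convex core volume of $Q(\psi^{-n}X,\psi^nX)$ minus $2n$ times the volume of the mapping torus converges.
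\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S$ be an oriented hyperbolic surface of finite type, other than the thrice-punctured sphere. Two points $X,Y$ of the Teichm\"uller space $\T=\T(S)$ determine a quasi-Fuchsian manifold $Q(X,Y)$. The projective structure on its $X$-end is recorded by a holomorphic quadratic differential $\beta_X(Y)$ on $X$, and $\beta_X$ is the Bers embedding.

The curve graph $\CC(S)$ is Gromov hyperbolic \cite{MM99}, and its boundary is the space of ending laminations \cite{Kla22}. Suppose that the short curves of $Y$ tend to $\lambda\in\partial\CC(S)$. By the ending lamination theorem of Minsky and Brock--Canary--Minsky \cite{Min99,Min10,BCM12}, the manifolds $Q(X,Y)$ converge, and the limit depends only on $X$ and $\lambda$. This argument identifies the limit by rigidity and gives no rate.

In this paper we prove that the convergence is uniformly exponential. Let $(Y|Y')_X$ be the Gromov product, in $\CC(S)$, of short curves on the three surfaces. Up to a bounded error, it is the length for which geodesics from $X$ to $Y$ and to $Y'$ travel together.

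\begin{thm}\label{thm:main}
There are $C,c>0$, depending only on $S$, such that for all $X,Y,Y'\in\T$,
\[
\int_X|\beta_X(Y)-\beta_X(Y')|\le C\,e^{-c\,(Y|Y')_X}.
\]
\end{thm}

There is no hypothesis on injectivity radii, or on the Teichm\"uller distance between $Y$ and $Y'$. Visual metrics on $\partial\CC(S)$ are comparable to $e^{-a(\cdot|\cdot)}$ for some $a>0$. Hence the singly degenerate group with end invariants $X$ and $\lambda$ is a H\"older function of $\lambda$.

There is a version in which both ends degenerate. Fix a curve $o$, and fix a Riemannian distance on the smooth part of the variety of characters with parabolic punctures.

\begin{thm}\label{thm:double}
There is $c>0$, depending only on $S$, with the following property. For distinct $\lambda_-,\lambda_+\in\partial\CC(S)$ there are $C$ and $D$ such that
\[
\dist\bigl(Q(X,Y),Q(X',Y')\bigr)\le C\bigl(e^{-c\,(X|X')_o}+e^{-c\,(Y|Y')_o}\bigr)
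\]
whenever $(X|\lambda_-)_o$, $(X'|\lambda_-)_o$, $(Y|\lambda_+)_o$ and $(Y'|\lambda_+)_o$ are at least $D$. In particular, a doubly degenerate group is a locally H\"older function of its pair of ending laminations.
\end{thm}

To our knowledge, no modulus of continuity in the ending lamination theorem was known in this generality. The closest results are the geometric inflexibility theorems. They say that a quasiconformal deformation of bounded dilatation has exponentially small effect deep in the convex core. McMullen \cite{McM96} proved this under bounds on the injectivity radius, and Brock--Bromberg \cite{BB11} proved it for manifolds without rank-one cusps.

Rank-one cusps are a real difficulty. Let $\psi$ be a pseudo-Anosov map of a punctured surface, and put $Q_n=Q(\psi^{-n}X,\psi^nX)$. A path through the cusp crosses the convex core of $Q_n$ in length $O(\log n)$, so exponential decay in the depth is only polynomial decay in $n$. Masai--Matsuda \cite{MM26} point out the lack of a suitable inflexibility theorem with cusps. For the once-punctured torus they replace it by Gu\'eritaud's triangulations \cite{Gue09}.

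Our analytic result says that shortcuts through cusps can be ignored. Let $N\subset M$ be the complement of the rank-one cusps, and let $E$ be the flat bundle of infinitesimal isometries; see Subsections~\ref{sub:cusps} and~\ref{sub:def}.

\begin{thm}[Inflexibility with cusps]\label{thm:inflex}
There are universal constants $C,c>0$ such that the following holds. Let $M$ be a geometrically finite hyperbolic 3-manifold. Let $\mu$ be a bounded Beltrami differential on an incompressible component $\Sigma$ of its conformal boundary. For $s\ge0$, let $N(s)$ be the set of points of $N$ whose distance from the end facing $\Sigma$, measured along paths in $N$, exceeds $s$. Then the deformation class $[\mu]\in H^1(M;E)$ is represented by a closed form $\omega_s$ with
\[
\int_{N(s)}|\omega_s|^2\le C\,e^{-cs}\,\|\mu\|_2^2 .
\]
\end{thm}

We need this theorem even when $S$ is closed. We pass from $Y$ to $Y'$ through noded surfaces. Once the boundary of a subsurface $V$ is pinched, Theorem~\ref{thm:inflex} shows that the effect of a deformation of $V$ decays exponentially in the curve graph of $V$. An induction on complexity then sums these effects along paths of arbitrary length.

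The idea of approaching the ending lamination theorem through maximal cusps and inflexibility is due to Brock, Bromberg, Evans and Souto, and is announced in \cite[Section 1]{BB11}. Estimates for the effect of pinching on the Bers embedding go back to McMullen \cite{McM91}. From the proof of the ending lamination theorem we use one consequence of Minsky's a priori bounds, Theorem~\ref{thm:minsky}.

Finally, we return to $Q_n$. Let $M_\psi$ be the mapping torus. The difference $\Vol(\core(Q_n))-2n\Vol(M_\psi)$ was shown to be bounded by Kojima--McShane \cite{KM18} and Brock--Bromberg \cite{BB16} for closed surfaces, and by Masai--Matsuda \cite{MM26} for $S_{1,1}$ and $S_{0,4}$. The last authors also raise the question of the rate at which the shapes of their tetrahedra converge \cite[Section 5]{MM26}.

\begin{coro}\label{cor:volume}
Let $\psi$ be a pseudo-Anosov map of a surface with at least one puncture, and let $X\in\T$.
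\begin{enumerate}
\item The characters of $Q_n$, and the cross-ratio of any four distinct marked parabolic fixed points, converge exponentially fast.
\item The sequence $\Vol(\core(Q_n))-2n\Vol(M_\psi)$ has a finite limit.
\end{enumerate}
\end{coro}

\section{Preliminaries}

\subsection{Notations}
A \emph{curve} is an isotopy class of essential, nonperipheral simple closed curves. A \emph{subsurface} is connected and essential, is neither an annulus nor a pair of pants, and may equal $S$.

\medskip
\begin{tabular}{r@{\quad:\quad}p{9cm}}
$\xi(V)$ & The number of curves in a pants decomposition of $V$.\\
$\CC(V),\ d_V$ & The curve graph of $V$ (the Farey graph if $\xi(V)=1$) and its distance.\\
$(a|b)_o$ & $\frac12\bigl(d_S(o,a)+d_S(o,b)-d_S(a,b)\bigr)$.\\
$AH(S)$ & The discrete faithful representations of $\pi_1S$ in $\mathrm{PSL}(2,\mathbb C)$ with parabolic punctures, up to conjugacy.\\
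$\|\mu\|_2$ & The $L^2$ norm with respect to hyperbolic area.
\end{tabular}
\medskip

The positive constants $C$ and $c$ may change from line to line. They are universal in Section~\ref{sec:inflex}. Elsewhere they depend only on $S$, unless we say otherwise.

\subsection{Teichm\"uller space and the curve graph}
As an argument of $d_V$, a hyperbolic surface stands for a vertex in the subsurface projection \cite{MM00} of a shortest pants decomposition. The choices change distances by a bounded amount.

The Weil--Petersson completion $\overline{\T}(V)$ is the space of noded surfaces \cite{Mas76}. We identify a pants decomposition with the point at which all of its curves are nodes. The following facts are standard; see \cite{Bro03}.
\begin{enumerate}
\item[(W1)] Every surface is within Weil--Petersson distance $C$ of its shortest pants decomposition. Two pants decompositions that differ by an elementary move are within distance $C$ of each other.
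\item[(W2)] On $\overline{\T}(V)$ we have $d_V\le C\,d_{\mathrm{WP}}+C$.
\end{enumerate}

\subsection{Kleinian surface groups}\label{sub:groups}
For $X\in\T$, the maps $Q(X,\cdot)$ and $\beta_X$ extend continuously to $\overline\T=\overline\T(S)$; see \cite{Ber70,Mask70,Abi77}. For noded $Y$, the manifold $Q(X,Y)=\HH/\Gamma$ is geometrically finite, and the nodes are parabolic. The domain of discontinuity has an invariant, simply connected component $\Omega_X$ covering $X$.

Let $V$ be a \emph{part} of $Y$, that is, a subsurface which is a component of the complement of the nodes. It is covered by a component $\Omega_V$ whose stabilizer $\Gamma_V\cong\pi_1V$ is quasi-Fuchsian. Varying the conformal structure of this part gives the quasiconformal deformations supported on $\Gamma\cdot\Omega_V$.

\begin{thm}[Minsky]\label{thm:minsky}
There is $L_1=L_1(S)$ such that, if $V$ is a part of $Y\in\overline\T$ and $d_V(X,Y)>L_1$, then some curve $\alpha$ in $V$ has $d_V(\alpha,X)\le L_1$ and has length at most $L_1$ in $Q(X,Y)$.
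\end{thm}

This follows from the a priori length bounds of \cite{Min10} and the large link lemma \cite[Lemma 6.2]{MM00}. It is contained in \cite[Theorem 1.2]{BBCM13}.

We also recall two facts about doubly degenerate groups. For distinct $\lambda_\pm\in\partial\CC(S)$, there are $X_k\to\lambda_-$ and $Y_k\to\lambda_+$ such that $Q(X_k,Y_k)$ converges to a doubly degenerate group with ending laminations $\lambda_\pm$ \cite{Thu86,Ohs90}. Moreover, every sequence in $AH(S)$ that converges algebraically to a doubly degenerate group converges strongly \cite[Section 9]{Can96}.

\subsection{Cusps, ends and width}\label{sub:cusps}
Fix $\epsilon_0>0$ smaller than the Margulis constant. In upper half-space coordinates $(x+iy,t)$, each rank-one cusp of $M=\HH/\Gamma$ has a neighborhood
\[
\{t\ge1\}/(x\sim x+\epsilon_0).
\]
These neighborhoods are embedded and disjoint. We let $N$ be the complement in $M$ of their subsets $\{t>3\}$, and give $N$ its path metric. Margulis tubes are not removed.

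The \emph{end} facing a component of the conformal boundary is the adjacent component of $M\setminus\core(M)$. In $\HH$, the region facing a component $\Omega$ of the domain of discontinuity is the union of the open half-spaces spanned by round discs in $\Omega$. The \emph{width} of a quasi-Fuchsian group is the distance in $N$ between its two ends, which we call the top and the bottom.

\subsection{Infinitesimal deformations}\label{sub:def}
We regard $\mathfrak g=\mathfrak{sl}(2,\mathbb C)$ both as the holomorphic vector fields on $\hat{\mathbb C}$ and as the Killing fields on $\HH$. The flat bundle $E=(\HH\times\mathfrak g)/\Gamma$ has the metric $|a|_p^2=|a(p)|^2+|(ia)(p)|^2$. Forms take values in $E$, and $d$ is the flat differential. A \emph{representative} of a cohomology class is a smooth closed form on all of $M$.

\begin{lem}\label{lem:gap}
There is a universal $C$ such that, on any complete hyperbolic 3-manifold, every 1-form $\alpha$ with $\alpha,d\alpha\in L^2$ satisfies
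\[
\inf_{\sigma\in C_c^\infty(E)}\|\alpha-d\sigma\|_{L^2}\le C\,\|d\alpha\|_{L^2}.
\]
\end{lem}

\begin{proof}
In the Weitzenb\"ock formula of Matsushima--Murakami \cite{MaMu63} for $E$-valued 1-forms, the term of order zero is positive definite; see also \cite{HK98,MP12}. Thus $\|\eta\|^2\le C(\|d\eta\|^2+\|d^*\eta\|^2)$ for compactly supported $\eta$. By completeness, this holds whenever $\eta$, $d\eta$ and $d^*\eta$ are in $L^2$. Apply it to the component $\eta$ of $\alpha$ orthogonal to $dC_c^\infty(E)$, for which $d^*\eta=0$ and $d\eta=d\alpha$.
\end{proof}

Let $\mu$ be a bounded $\Gamma$-invariant Beltrami differential, and let $v$ be a continuous vector field on $\hat{\mathbb C}$ with $\bar\partial v=\mu$. The cocycle $g\mapsto g_*v-v\in\mathfrak g$ defines the class $[\mu]\in H^1(M;E)$. Up to sign, it is the tangent vector to the quasiconformal deformation. Parabolics remain parabolic, so $[\mu]$ vanishes on every rank-one cusp. Off the support of $\mu$, the variation of the Schwarzian derivative is
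\[
v'''(z)=B\mu(z):=-\frac6\pi\int\frac{\mu(w)}{(z-w)^4}\,dA(w).
\]
If $\Omega\subset\mathbb C$ is simply connected with hyperbolic density $\rho_\Omega$, Koebe's theorem gives
\begin{equation}\label{eq:koebe}
\int_{\mathbb C\setminus\Omega}\frac{dA(w)}{|z-w|^4}\le\frac{\pi}{\dist(z,\partial\Omega)^2}\le4\pi\rho_\Omega(z)^2\qquad(z\in\Omega).
\end{equation}

\section{Inflexibility in the presence of cusps}\label{sec:inflex}

Until the end of Subsection~\ref{sub:decay}, let $M$, $\Sigma$ and $\mu$ be as in Theorem~\ref{thm:inflex}. Let $U$ be the end facing $\Sigma$.

\subsection*{Strategy of the proof}
If a closed form is multiplied by a slowly varying cutoff function, the product is almost closed. By Lemma~\ref{lem:gap} it is almost exact, so we obtain a representative with much less energy beyond the cutoff. We want to iterate this with cutoffs that are functions of $y$ in the cusps. Their gradients are unbounded, and harmonic representatives, as used in \cite{BB11}, are not suited to them. We use instead representatives that are multiples of $dy$ in the cusps. For these, the cusps contribute no error at all.

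\subsection{A first representative}

\begin{lem}\label{lem:first}
The class $[\mu]$ has a representative $\omega$ with $\int_{M\setminus U}|\omega|^2\le C\|\mu\|_2^2$.
\end{lem}

\begin{proof}
For $p\in\HH$, let $m_p$ be the visual probability measure. Let $\sigma_v(p)\in\mathfrak g$ be the $L^2$-orthogonal projection of $v$ to $\mathfrak g$, for the visual metric at $p$. This construction is M\"obius equivariant and is the identity on $\mathfrak g$. Hence $\omega_0=d\sigma_v$ descends to $M$ and represents $[\mu]$.

At a given $p$, the map $v\mapsto d\sigma_v(p)$ is integration against a smooth kernel, and it vanishes on $\ker\bar\partial=\mathfrak g$. By Hodge theory on the sphere, it is also integration of $\bar\partial v$ against a smooth kernel. Equivariance then gives
\begin{equation}\label{eq:visual}
|\omega_0(p)|\le C\int|\mu|\,dm_p .
\end{equation}

Let $h$ be the distance to the convex core. Choose a 1-Lipschitz function $\chi$ that vanishes on $U\cap\{h\ge2\}$ and equals $1$ off $U\cap\{h>1\}$. In the other ends, the support of $\mu$ has visual measure $O(e^{-2h})$, since it lies beyond a support plane at distance $h$. By geometric finiteness, $\{h\le s\}$ has volume $O(e^{2s})$. Therefore $\chi\omega_0\in L^2$.

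Let $A\subset\HH$ be the preimage of $\{1\le h\le2\}$, and put $m=\int_Am_p\,dV(p)$. By \eqref{eq:visual}, the Cauchy--Schwarz inequality and unfolding,
\[
\|d(\chi\omega_0)\|_{L^2}^2\le C\int_{A/\Gamma}\int|\mu|^2\,dm_p\,dV(p)=C\int_\Sigma|\mu|^2\,dm .
\]

We claim that on $\Sigma$ the measure $m$ is at most $C$ times hyperbolic area. Move a given point of a component $\Omega$ covering $\Sigma$ to $\infty$, so that $\hat{\mathbb C}\setminus\Omega$ contains $0$ and has diameter $1$. Since $\Omega$ is simply connected, its hyperbolic density at $\infty$ in the coordinate $1/z$ is at least $1/2$. In the same coordinate, the density of $m$ is
\[
\frac1\pi\int_At^2\,dV=\frac1\pi\int_A\frac{dt}{t}\,dx\,dy .
\]
The set $A$ lies over a disc of bounded radius. Along any geodesic, $(\sinh h)''\ge\sinh h$ in the sense of distributions, so the geodesic spends bounded time in $A$. Applying this to vertical geodesics proves the claim.

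By Lemma~\ref{lem:gap}, there is $\sigma$ with $\|\chi\omega_0-d\sigma\|_{L^2}\le C\|\mu\|_2$. Take $\omega=\omega_0-d\sigma$.
\end{proof}

\subsection{A normal form in the cusps}
In a rank-one cusp, the flat sections of $E$ are the multiples of the translation field $e=\partial/\partial z$. Its norm is $\sqrt2/t$. For $j\in\mathbb Z$, put
\[
B_j=\{|y-j|<1,\ 2<t<3\}\subset N .
\]

\begin{lem}\label{lem:normal}
Every representative $\omega$ of $[\mu]$ can be modified, inside the sets $\{t>2\}$, to a representative $\omega^\flat$ with the following properties in each cusp.
\begin{enumerate}
\item On $\{t\ge3\}$ we have $\omega^\flat=g(y)\,dy\otimes e$ for some function $g$.
\item For every $j$,
\[
\int_{\{t\ge2,\ j\le y\le j+1\}}|\omega^\flat|^2\le C\int_{B_j\cup B_{j+1}}|\omega|^2 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Since $[\mu]$ vanishes on the cusp, $\omega=d\sigma$ there. Translation in $y$ identifies all the $B_j$, together with $E$ and $e$. The Poincar\'e inequality on this one domain gives numbers $a_j\in\mathbb C$ with
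\[
\|\sigma-a_je\|_{L^2(B_j)}\le C\|\omega\|_{L^2(B_j)} .
\]
Comparison on $B_j\cap B_{j+1}$ gives $|a_{j+1}-a_j|\le C\|\omega\|_{L^2(B_j\cup B_{j+1})}$.

Fix a smooth partition of unity $\{\phi(y-j)\}$ with $\phi$ supported in $(-1,1)$. Fix a smooth function $\kappa(t)$ that is $0$ for $t\le2$ and $1$ for $t\ge3$. Set
\[
a(y)=\sum_ja_j\phi(y-j),\qquad\tau=\sigma-a(y)e,\qquad\omega^\flat=\omega-d(\kappa\tau).
\]
Then
\[
\omega^\flat=(1-\kappa)\,\omega-\kappa'\,dt\otimes\tau+\kappa\,a'(y)\,dy\otimes e,
\]
which proves (1). The first two terms are supported in $\{t\le3\}$ and satisfy (2) by the inequalities above. For the third, $|dy\otimes e|=\sqrt2$, and $|a'|\le C|a_{j+1}-a_j|$ on $[j,j+1]$. The region of integration in (2) has volume $\epsilon_0/8$, so (2) follows.
\end{proof}

\subsection{Exponential decay}\label{sub:decay}
Let $r_0$ be the distance in $N$ to $U\cap N$. On each collar $\{1\le t\le3\}$, it differs by a bounded amount from the Lipschitz function $y\mapsto r_0(iy,3)$. Interpolating over $1\le t\le2$ and smoothing, we obtain a smooth function $r$ on $M$ such that
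\begin{equation}\label{eq:r}
|r-r_0|\le C\ \text{ and }\ |dr|\le C\ \text{ on }N,\qquad r=r(y)\ \text{ on each }\{t\ge2\}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:inflex}]
Let $b$ be a universal bound for $|r-r_0|$ and for the oscillation of $r$ on each $B_j\cup B_{j+1}$. Put
\[
\mathcal E(s)=\inf\Bigl\{\int_{N\cap\{r>s\}}|\omega|^2:\ \omega\text{ represents }[\mu]\Bigr\}.
\]
Lemma~\ref{lem:first} gives $\mathcal E(b)\le C\|\mu\|_2^2$.

Let $s\ge b$, and let $\omega$ be a representative for which $I=\int_{N\cap\{r>s\}}|\omega|^2$ is finite. By Lemma~\ref{lem:normal}(2),
\[
\int_{\{r>s+b\}}|\omega^\flat|^2\le CI,
\]
where the integral now includes the cusps. Given $T>0$, let $\chi$ be a function of $r$ that is $0$ for $r\le s+b$, is $1$ for $r\ge s+b+T$, and has slope at most $2/T$. Then $\chi\omega^\flat\in L^2(M)$.

Outside $N$, both $d\chi$ and $\omega^\flat$ are multiples of $dy$, so $d(\chi\omega^\flat)=d\chi\wedge\omega^\flat=0$. Inside $N$ we have $|d\chi|\le C/T$. Hence
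\[
\|d(\chi\omega^\flat)\|_{L^2}^2\le CT^{-2}I .
\]
For $\sigma\in C_c^\infty(E)$, the form $\omega^\flat-d\sigma$ represents $[\mu]$, and it equals $\chi\omega^\flat-d\sigma$ where $r>s+b+T$. Lemma~\ref{lem:gap} therefore gives
\[
\mathcal E(s+b+T)\le CT^{-2}\,\mathcal E(s).
\]
Fix $T$ with $CT^{-2}\le1/2$, and iterate. Since $N(s+b)\subset\{r>s\}$, this proves the theorem for $s\ge2b$. For smaller $s$, use Lemma~\ref{lem:first}.
\end{proof}

\subsection{The interaction between the two ends}

\begin{prop}\label{prop:pairing}
Let $\Gamma$ be a quasi-Fuchsian group of width $R$, with components $\Omega_\pm$. If $\mu$ and $\nu$ are bounded invariant Beltrami differentials supported on $\Omega_+$ and $\Omega_-$ respectively, then
\[
\Bigl|\int_{\Omega_-/\Gamma}\nu\,B\mu\Bigr|\le C\,e^{-cR}\,\|\mu\|_2\,\|\nu\|_2 .
\]
\end{prop}

\begin{proof}
Schur's test and \eqref{eq:koebe} give the bound $C\|\mu\|_2\|\nu\|_2$. So we may assume that $R$ is large and, by density, that $\nu$ is smooth with compact support in $\Omega_-/\Gamma$.

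We first express the integral as a cup product. This is a classical computation in Eichler cohomology; compare the reciprocity law in \cite{McM00}. Normalize the invariant bilinear form on $\mathfrak g$ by $\langle\frac12(\zeta-z)^2\partial_\zeta,a\rangle=a(z)$. For representatives $\alpha$ of $[\mu]$ and $\eta$ of $[\nu]$, put
\begin{equation}\label{eq:cup}
J=\int_F\langle\alpha\wedge\eta\rangle-\int_{\partial F}\langle\sigma,\eta\rangle .
\end{equation}
Here $\sigma$ is a primitive of $\alpha$ on the cusps, and $F$ is a compact oriented surface representing the generator of $H_2(N,\partial N)$. Both classes vanish on the cusps, so Stokes' theorem shows that $J$ is independent of these choices.

Since $J$ is topological, we may compute it on a truncation of $\Omega_-/\Gamma$. For a smooth vector field $u$ on $\Omega_-$, set
\[
j(u)=\bigl(u+u_z(\zeta-z)+\tfrac12u_{zz}(\zeta-z)^2\bigr)\partial_\zeta .
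\]
The operator $j$ is M\"obius equivariant and is the identity on $\mathfrak g$. So if $\bar\partial v=\mu$ and $\bar\partial u=\nu$, then $dj(v)$ and $dj(u)$ represent $[\mu]$ and $[\nu]$. We have $dj(v)=\frac12B\mu(z)(\zeta-z)^2\partial_\zeta\,dz$, while the value of $dj(u)$ at $\zeta=z$ is $\nu\,d\bar z$. Thus
\[
\langle dj(v)\wedge dj(u)\rangle=\nu\,B\mu\,dz\wedge d\bar z .
\]
Near a puncture, placed at $\infty$, the functions $v'''$ and $u'''$ are holomorphic, periodic and $O(y^{-2})$. They therefore decay exponentially, and the boundary term in \eqref{eq:cup} tends to zero as the truncation recedes. Hence $|J|=2\,|\int\nu\,B\mu|$.

Now let $r$ be the function \eqref{eq:r} for the end facing $\Omega_+$, and put $A=N\cap\{R/2\le r\le R/2+1\}$. This is a compact subset of the convex core. By Theorem~\ref{thm:inflex}, we can choose $\alpha$ with $\|\alpha\|_{L^2(A)}\le Ce^{-cR}\|\mu\|_2$. By Lemmas~\ref{lem:first} and~\ref{lem:normal} for the other end, we can choose $\eta$ in normal form with $\|\eta\|_{L^2(A)}\le C\|\nu\|_2$.

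Every regular level set of $r$ in $A$ separates the two ends in $N$, so it can serve as $F$. Its boundary consists of horocycles on which $y$ is constant, and $\eta$ vanishes along them. Averaging \eqref{eq:cup} over the levels with the coarea formula gives
\[
|J|\le C\int_A|\alpha|\,|\eta|\le Ce^{-cR}\|\mu\|_2\|\nu\|_2 .\qedhere
\]
\end{proof}

\section{Bounding the distance between surface groups}

\subsection{Bounding the width from below}\label{sub:width}
The counting argument here is a standard one; compare \cite{BB11,APT22}.

Let $M$ be a quasi-Fuchsian manifold for a subsurface $V$. A \emph{Lipschitz surface} is a 1-Lipschitz map $f\colon Z\to\core(M)$ in the homotopy class of the marking, where $Z\in\T(V)$. Remove from $Z$ the cusp neighborhoods bounded by horocycles of length $\epsilon_0/4$. We call the image of what remains the \emph{body} of $f$.

The removed neighborhoods map outside $N$. Since $f$ separates the two ends homologically, its body meets every path in $N$ from the bottom to the top. By the thick--thin decomposition of $Z$, there is $L_0=L_0(S)$ such that each point of the body lies on the image of a loop of length at most $L_0$ that represents a curve. We take $L_0$ larger than the Bers constant.

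A \emph{chain} is a finite sequence of Lipschitz surfaces in which consecutive members have a common curve of length at most $L_0$. Canary's interpolation of simplicial hyperbolic surfaces \cite{Can96} joins any two curves by a continuous family of Lipschitz surfaces, with the end surfaces realizing the two curves with lengths bounded in terms of their lengths in $M$; see also \cite{APT22}. Subdividing the family gives a chain. We enlarge $L_0$ so that any Lipschitz surface can be put at the head of such a chain, by way of its shortest curve.

\begin{lem}\label{lem:count}
If a path $\delta$ in $N$ of length $\ell$ meets the body of every member of a chain $Z_0,\dots,Z_m$, then $d_V(Z_0,Z_m)\le C(\ell+1)$.
\end{lem}

\begin{proof}
For each $j$, choose a curve $\gamma_j$ represented on $Z_j$ by a loop of length at most $L_0$ whose image meets $\delta$. Curves of bounded length on one surface have bounded intersection number, so $d_V(\gamma_j,\gamma_{j+1})\le C$.

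Only boundedly many curves have a loop of length at most $L_0$ meeting a given unit subarc of $\delta$. Indeed, if the subarc is deep in a Margulis tube, the only such curve is the core. Otherwise the injectivity radius on the subarc is bounded below, because it lies in $N$. Packing balls in $\HH$ then bounds the number of loops.

Thus there are at most $C(\ell+1)$ distinct curves among the $\gamma_j$. Deleting the segments between repetitions proves the lemma.
\end{proof}

\begin{lem}\label{lem:width}
Let $Q(X,Y)=\HH/\Gamma$ with $Y\in\overline\T$, and let $V$ be a part of $Y$. The width $R_V$ of $\Gamma_V$ satisfies $R_V\ge c\,d_V(X,Y)-C$.
\end{lem}

\begin{proof}
We may assume that $d_V(X,Y)>L_1$. Let $\alpha$ be given by Theorem~\ref{thm:minsky}, and let $\alpha'$ be a shortest curve on the part $V$ of $Y$. Both have bounded length in $\HH/\Gamma_V$, the second by Bers' inequality \cite{Ber70}. Join them by a chain in $\HH/\Gamma_V$. Then apply Lemma~\ref{lem:count} to any path between the two ends of this manifold that avoids its cusps.
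\end{proof}

\begin{prop}\label{prop:derivative}
Let $V$ be a part of $Y\in\overline\T$, and let $\dot Y$ be an infinitesimal deformation of that part. Then
\[
\int_X|d\beta_X(\dot Y)|\le C\,e^{-c\,d_V(X,Y)}\,\|\dot Y\|_{\mathrm{WP}} .
\]
\end{prop}

\begin{proof}
Represent $\dot Y$ by a harmonic Beltrami differential $\mu$, lifted to $\Gamma\cdot\Omega_V$. Then $d\beta_X(\dot Y)=B\mu$ on $\Omega_X$. Let $\nu$ be a Beltrami differential on $X$ with $\|\nu\|_\infty\le1$, lifted to $\Omega_X$. The kernel of $B$ is symmetric, and the double integral converges absolutely by \eqref{eq:koebe}. Unfolding gives
\[
\int_{\Omega_X/\Gamma}\nu\,B\mu=\int_{\Omega_V/\Gamma_V}\mu\,B\nu .
\]
Let $\Omega'_V$ be the other component of the quasi-Fuchsian group $\Gamma_V$. It contains $\Omega_X$. Extended by zero, $\nu$ is a $\Gamma_V$-invariant Beltrami differential on $\Omega'_V$, and its $L^2$ norm on $\Omega'_V/\Gamma_V$ is at most $(2\pi|\chi(V)|)^{1/2}$. By Proposition~\ref{prop:pairing} for $\Gamma_V$, the right side has absolute value at most $Ce^{-cR_V}\|\mu\|_2$. Apply Lemma~\ref{lem:width} and take the supremum over $\nu$.
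\end{proof}

\subsection{Summation over subsurfaces}
The case $V=S$ of Proposition~\ref{prop:derivative} cannot simply be integrated, because a bounded set in $\CC(S)$ corresponds to a set of infinite Weil--Petersson diameter. The estimates for proper subsurfaces compensate for this.

By a \emph{$V$-stratum} we mean a copy of $\T(V)$ in $\overline\T$, obtained by pinching $\partial V$ and a pants decomposition of the complement of $V$.

\begin{prop}\label{prop:sum}
Let $f$ be a continuous map from $\overline\T$ to a normed space. Let $a>0$, and choose a vertex $o_V\in\CC(V)$ for each subsurface $V$. Suppose that on every $V$-stratum, the local Weil--Petersson Lipschitz constant of $f$ at $Y$ is at most $e^{-a\,d_V(o_V,Y)}$. Then
\[
\|f(Y)-f(Y')\|\le C\,e^{-c\,(Y|Y')_{o_S}}\qquad(Y,Y'\in\T),
\]
where $C$ and $c$ depend only on $S$ and $a$.
\end{prop}

\begin{proof}
Let $P$ and $P'$ be pants decompositions that contain $\partial V$ and differ by an elementary move inside $V$. By (W1), a path of bounded length in a $V$-stratum joins points arbitrarily close to $P$ and $P'$. By (W2), it stays within bounded distance of $P$ in $\CC(V)$. Integrate along this path and use continuity. After dividing $f$ by a constant, we obtain
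\begin{equation}\label{eq:move}
\|f(P)-f(P')\|\le e^{-a\,d_V(o_V,\gamma)}\quad\text{for every }\gamma\in P\cap\CC(V).
\end{equation}
In the same way, if $P$ is a shortest pants decomposition of $Y\in\T$, then
\begin{equation}\label{eq:pinch}
\|f(Y)-f(P)\|\le C\,e^{-a\,d_S(o_S,Y)} .
\end{equation}

\emph{Claim.} Let $\xi(V)\le k$, and let $\mathcal P$ be the set of pants decompositions in the closure of a $V$-stratum. Let $0<\epsilon\le1$. If every elementary move in $\mathcal P$ changes $f$ by at most $\epsilon$, then
\[
\diam f(\mathcal P)\le C_k\,\epsilon^{2^{-k}} .
\]

We use induction on $k$. Put $\epsilon_j=\min(\epsilon,e^{-aj})$, so that $\epsilon_j\le\epsilon^{1/2}e^{-aj/2}$.

If $\xi(V)=1$, the elements of $\mathcal P$ are the vertices of $\CC(V)$, and the elementary moves are its edges. Join each vertex to $o_V$ by a geodesic. By \eqref{eq:move}, $\diam f(\mathcal P)\le2\sum_j\epsilon_j\le C\epsilon^{1/2}$.

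Suppose that $1<\xi(V)\le k$. For a curve $\gamma$ in $V$, let $\mathcal P_\gamma$ consist of the elements of $\mathcal P$ that contain $\gamma$, and put $j=d_V(o_V,\gamma)$. By \eqref{eq:move}, every move within $\mathcal P_\gamma$ changes $f$ by at most $\epsilon_j$. The surface $V\setminus\gamma$ has at most two components, and each is a pair of pants or a subsurface of smaller complexity. Applying the inductive hypothesis to one component at a time gives
\begin{equation}\label{eq:link}
\diam f(\mathcal P_\gamma)\le2C_{k-1}\,\epsilon_j^{2^{1-k}}\le2C_{k-1}\,\epsilon^{2^{-k}}e^{-aj2^{-k}} .
\end{equation}
Adjacent vertices $\gamma,\gamma'$ of $\CC(V)$ are disjoint curves, so $\mathcal P_\gamma\cap\mathcal P_{\gamma'}\ne\emptyset$. Summing \eqref{eq:link} along geodesics from $o_V$ proves the claim.

Now let $P$ and $P'$ be shortest pants decompositions of $Y$ and $Y'$. Let $\gamma_0,\dots,\gamma_m$ be a geodesic in $\CC(S)$ from a curve of $P$ to a curve of $P'$. Use \eqref{eq:move} if $\xi(S)=1$, and otherwise use \eqref{eq:link} with $V=S$ and $\epsilon=1$. In both cases,
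\[
\|f(P)-f(P')\|\le C\sum_{i=0}^me^{-c\,d_S(o_S,\gamma_i)} .
\]
By the triangle inequality,
\[
d_S(o_S,\gamma_i)\ge\max\{d_S(o_S,\gamma_0)-i,\ d_S(o_S,\gamma_m)-m+i\}=(\gamma_0|\gamma_m)_{o_S}+|i-i_0|,
\]
where $i_0$ is the real number at which the two expressions agree. So the sum is at most $Ce^{-c(Y|Y')_{o_S}}$. Together with \eqref{eq:pinch}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $o_V$ be the projection of $X$ to $\CC(V)$. By Proposition~\ref{prop:derivative}, a fixed multiple of $\beta_X$ satisfies the hypothesis of Proposition~\ref{prop:sum} for the $L^1$ norm. All the constants are independent of $X$.
\end{proof}

\subsection{Doubly degenerate limits}
Let $M_\infty=\lim Q(X_k,Y_k)$ be the doubly degenerate manifold with ending laminations $\lambda_\pm$ from Subsection~\ref{sub:groups}. In this subsection, $C$ may depend on $M_\infty$, on $o$ and on the Riemannian distance. The constant $c$ still depends only on $S$.

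By strong convergence, any given compact part of $M_\infty$ embeds almost isometrically, respecting markings, in every $M\in AH(S)$ close enough to $M_\infty$. So there is a neighborhood $\mathcal U$ of $M_\infty$ in $AH(S)$ whose members have the following properties.
\begin{enumerate}
\item[(a)] There is a compact connected submanifold $K\subset N$ of diameter at most $C$, in which fixed generators of $\pi_1S$ are represented by based loops of length at most $C$. If a closed form $\omega$ represents a tangent vector to the character variety, then that vector has norm at most $C\|\omega\|_{L^2(K)}$.
\item[(b)] The interior of the convex core contains a properly embedded level surface $F$ such that $F\cap N$ is connected and meets $K$. The curves having a loop of length at most $L_0$ that meets $F$ belong to a finite set $\mathcal F$, independent of $M$.
\end{enumerate}
For the estimate in (a), take a primitive of $\omega$ on a fixed connected region of the universal cover of $K$ that contains a ball and its translates by the generators. After subtracting the mean, the Poincar\'e inequality bounds the cocycle on the generators. For (b), transplant a level surface of $M_\infty$ and extend it vertically into the cusps. A nonperipheral loop of bounded length cannot go deep into a cusp. So if it meets $F$, it lies in the image of a fixed compact set.

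\begin{lem}\label{lem:middle}
Let $Q(X,Y)\in\mathcal U$ with $Y\in\overline\T$, and let $V$ be a part of $Y$. Put $o_S=o$, and for $V\ne S$ let $o_V$ be the projection of $X$. The distance $\ell$ in $N$ from $K$ to the end facing $V$ satisfies
\[
\ell\ge c\,d_V(o_V,Y)-C .
\]
\end{lem}

\begin{proof}
Suppose first that $V\ne S$. Let $\tilde U\subset\HH$ be the region facing $\Omega_V$, and let $\tilde N$ be the preimage of $N$. If $g\in\Gamma\setminus\Gamma_V$, then $g\Omega_V\subset\Omega'_V$. So $\tilde U$ and $g\tilde U$ project to opposite ends of $\HH/\Gamma_V$. Every horoball removed for $\Gamma_V$ is also removed for $\Gamma$. Hence distinct translates of $\tilde U$ are at distance at least $R_V$ in $\tilde N$.

Lift the base point of $K$ to a point $p$, and choose a translate $\tilde U'$ within distance $\ell+C$ of $p$. Since $\Gamma_V\ne\Gamma$, one of the generators $g$ based at $p$ moves $\tilde U'$. Going from $\tilde U'$ to $p$, then to $gp$, then to $g\tilde U'$ gives $R_V\le2\ell+C$. Now apply Lemma~\ref{lem:width}.

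Suppose next that $V=S$. Take a chain that begins with the top boundary of the convex core and ends at a surface on which $o$ has bounded length. By Sullivan's theorem \cite{EM87}, its first member is within bounded distance of $Y$ in $\CC(S)$. Cut the chain just before the first member, if any, on which a curve of $\mathcal F$ has length at most $L_0$. If nothing remains, then $d_S(o,Y)\le C$ and we are done. Otherwise, the last remaining member is within distance $C$ of $o$.

By (b), the bodies of the remaining members miss $F$. Consecutive bodies contain homotopic loops of length at most $L_0$, representing a curve not in $\mathcal F$. The geodesic homotopy between these loops passes through loops of length at most $L_0$, so it also misses $F$. The first body lies above $F$, and therefore all of them do.

Let $\delta$ be a path in $N$ from the top end to $F$. It can be continued to the bottom end within $N$, on or below $F$. The whole path meets every body and the continuation meets none, so $\delta$ meets every body. Lemma~\ref{lem:count} completes the proof.
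\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:double}]
Choose $\epsilon>0$ so that $\mathcal U$ contains all points of $AH(S)$ within $4\epsilon$ of $M_\infty$. Suppose that $Q(X,Y)$ is within $2\epsilon$ of $M_\infty$, and put
\[
f(Z)=\min\{\epsilon,\ \dist(Q(X,Y),Q(X,Z))\}\qquad(Z\in\overline\T).
\]
Where $Q(X,Z)\notin\mathcal U$, this function is locally constant. Elsewhere, Theorem~\ref{thm:inflex}, property (a) and Lemma~\ref{lem:middle} bound its local Lipschitz constant on a $V$-stratum by $Ce^{-c\,d_V(o_V,Z)}$. Proposition~\ref{prop:sum} gives
\begin{equation}\label{eq:oneside}
\min\{\epsilon,\ \dist(Q(X,Y),Q(X,Y'))\}\le C\,e^{-c\,(Y|Y')_o}.
\end{equation}
The same estimate holds with the two ends exchanged.

Let $(X|\lambda_-)_o$ and $(Y|\lambda_+)_o$ be at least $D$. By hyperbolicity, $(X|X_k)_o$ and $(Y|Y_k)_o$ are at least $D-C$ for large $k$. Start from $Q(X_k,Y_k)$, replace $Y_k$ by $Y$, and then replace $X_k$ by $X$. If $D$ is large, \eqref{eq:oneside} shows that each replacement moves the group by less than $\epsilon/2$. So every such $Q(X,Y)$ is within $2\epsilon$ of $M_\infty$.

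We may therefore apply \eqref{eq:oneside} to pass from $Q(X,Y)$ to $Q(X,Y')$, and then to $Q(X',Y')$. For large $D$ its right side is less than $\epsilon$, so the minimum may be omitted. This is the stated inequality. Letting the four surfaces tend to boundary points gives the H\"older continuity.
\end{proof}

\section{Geometric Application: Pseudo-Anosov Iteration}

\begin{proof}[Proof of Corollary~\ref{cor:volume}]
Let $\Lambda_\pm\in\partial\CC(S)$ be the attracting and repelling fixed points of $\psi$. The manifolds $Q_n$ converge to the infinite cyclic cover $M_\infty$ of $M_\psi$ \cite{Thu86,McM96}. Orbits of $\psi$ in $\CC(S)$ are quasigeodesics \cite{MM99}, so $(\psi^{\pm n}X|\Lambda_\pm)_o$ grows linearly in $n$. For large $m$ and $n$, Theorem~\ref{thm:double} gives
\begin{equation}\label{eq:rate}
\dist\bigl(Q(\psi^{-m}X,\psi^nX),M_\infty\bigr)\le C\,e^{-c\min(m,n)},
\end{equation}
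where the constants now depend on $\psi$ and $X$. Cross-ratios of marked parabolic fixed points are holomorphic functions near $M_\infty$. This proves (1).

For (2), fix an ideal triangulation $T$ of $S$ and a sequence of flips from $T$ to $\psi T$. In any $M\in AH(S)$, distinct cusps of the universal cover of $S$ have distinct parabolic fixed points. So $T$ straightens to a pleated surface $F(T)$, and each flip straightens to an ideal tetrahedron, possibly flat or negatively oriented.

Let $\mathcal V(M)$ be the sum of the signed volumes of these tetrahedra. It is the signed volume between $F(T)$ and $F(\psi T)$, and it is a smooth function near each point of $AH(S)$. In $M_\infty$ the tetrahedra project to a fundamental cycle of $M_\psi$, so $\mathcal V(M_\infty)=\Vol(M_\psi)$.

Put $k=2n$, so that $Q_n$ is isometric to $Q(X,\psi^kX)$. Signed volumes are additive, and hence
\begin{align*}
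\Vol(\core(Q_n))-k\Vol(M_\psi)&=w_-(k)+w_+(k)\\
&\quad+\sum_{j=0}^{k-1}\Bigl(\mathcal V\bigl(Q(\psi^{-j}X,\psi^{k-j}X)\bigr)-\mathcal V(M_\infty)\Bigr).
\end{align*}
Here $w_-(k)$ is the signed volume between the bottom boundary of the core and $F(T)$ in $Q(X,\psi^kX)$. Likewise, $w_+(k)$ is the signed volume between $F(T)$ and the top boundary in $Q(\psi^{-k}X,X)$.

By Theorem~\ref{thm:main}, the $j$-th summand converges as $k\to\infty$ when either $j$ or $k-j$ is fixed. Together with \eqref{eq:rate}, this shows that it is $O(e^{-c\min(j,k-j)})$. Dominated convergence, applied to each half of the range of $j$, shows that the sum converges.

It remains to treat $w_-(k)$, since $w_+(k)$ is symmetric. As $\beta_X(\psi^kX)$ converges, the normalized Riemann maps onto $\Omega_X$ converge locally uniformly. The limit group is singly degenerate, so the image of the limit map is its whole domain of discontinuity. Hence the limit sets converge in the Hausdorff topology, and the convex hulls converge on compact subsets of $\HH$.

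It follows that the bottom boundaries converge outside the cusps. So do the surfaces $F(T)$. Above a fixed height in each cusp, both surfaces are vertical, over periodic curves in $\mathbb C$ that converge uniformly. Since $\int_1^\infty t^{-3}\,dt<\infty$, the signed volume between them converges there as well. Thus $w_-(k)$ converges.
\end{proof}

\end{document}
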